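# Universality classes of spin transport in the Heisenberg hierarchy: a proof of logarithmic and normal diffusion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study infinite-temperature spin transport generated by the higher conserved charges $H^{(k)}$ of the spin-1/2 Heisenberg chain, without hydrodynamic assumptions. For every $k\ge4$ the second moment of the spin correlator lies between two multiples of $t$, so diffusion is normal. For the chiral Hamiltonian $H^{(3)}$ the diffusion coefficient diverges at least as $\log t$ and at most as a power of $\log t$. We also prove that exchange noise of any strength keeps spin diffusion finite in every finite-range isotropic spin-1/2 chain, and we obtain the exact diffusion constant of the noisy Heisenberg chain.

**Introduction.** Which transport laws are compatible with rotational symmetry in one dimension? De Nardis, Medenjak, Karrasch and Ilievski [1] proposed a classification containing two kinds of logarithmically enhanced diffusion. For the Heisenberg hierarchy they combined generalized hydrodynamics with the scaling argument of Ref. [2]. They predicted a diffusion coefficient that grows as $t^{1/3}$ for $H^{(2)}$, grows as $\log t$ for $H^{(3)}$, and stays finite for higher flows. They noted that a one-loop calculation [3] gives $\sqrt{\log t}$ instead, and that their argument might not distinguish the two.

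The logarithm they predicted for non-integrable chains was later contested by effective field theory [4]. For the Heisenberg chain with noisy couplings, Ref. [5] reported a logarithm, whereas a second-order expansion about strong noise gives a finite answer [6].

Rigorous work began with diffusive lower bounds from quadratic charges [7,8]. Takasan [9] recently proved that the second moment grows as $t^{4/3+o(1)}$ for $H^{(2)}$, and reports related derivations in Refs. [10], some including the prefactor. In the diffusive easy-axis chain his bounds are $ct$ and $Ct\log^2t$, which do not separate normal from logarithmic diffusion. To our knowledge, two questions have remained without a rigorous answer:

(i) Do the higher flows realize two distinct classes with dynamical exponent $z=2$?

(ii) Can a logarithm survive noise that respects the symmetry?

The answer to (i) is yes. For exchange noise, the answer to (ii) is no.

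**Spin transport in the non-magnetized sector.** We work on the infinite spin-1/2 chain with the normalized trace $\langle\cdot\rangle$. Write $S_x=S^z_x$ and define

$$M(t)=\sum_x x^2\langle S_x(t)S_0\rangle,\qquad \mathfrak D(t)=\frac2{t^2}\int_0^\infty e^{-t'/t}M(t')\,dt' .$$

For Hamiltonian dynamics, $\mathfrak D(t)=4\int_0^\infty e^{-t'/t}\sum_x\langle j_x(t')j_0\rangle\,dt'$ is the regularized Green–Kubo integral of the spin current $j$.

**Integrable isotropic magnets.** Let $H^{(k)}$ be the $(k-1)$th logarithmic derivative of the transfer matrix at the shift point. Thus $H^{(2)}=\sum_xP_{x,x+1}$, where $P$ permutes two spins, and $H^{(3)}\propto\sum_x\vec S_x\cdot(\vec S_{x+1}\times\vec S_{x+2})$.

**Theorem 1.** There are positive constants such that, for all large $t$,

$$ct\le M(t)\le Ct\qquad(k\ge4),$$

$$c\log t\le\mathfrak D(t)\le C\log^7t,\qquad M(t)\le Ct\log^7t\qquad(k=3).$$

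The same bounds hold for any finite real combination of the $H^{(m)}$ whose lowest term is $H^{(k)}$.

The $\sqrt{\log t}$ law is therefore excluded. Together with Ref. [9], the theorem classifies all finite combinations of the charges:

| Lowest charge | $z$ | $\mathfrak D(t)$ |
|---|---|---|
| $H^{(2)}$ | $3/2$ | $t^{1/3+o(1)}$ |
| $H^{(3)}$ | $2$ | between $c\log t$ and $C\log^7t$ |
| $H^{(k)}$, $k\ge4$ | $2$ | between two positive constants |

*The mechanism.* As in Refs. [9,10], transfer matrices act on observables as commuting unitaries. The generator of $H^{(k)}$ is a linear superposition of their phases. The fusion relation [11] says that the corresponding combination $W$ of the unitaries vanishes, but this holds only weakly. With a regulator $\epsilon$, the norm of $W$ stays finite while $W$ decorrelates over rapidity differences of order $\epsilon$.

This decorrelation is the main new estimate. Choosing $\epsilon\sim1/t$ controls the linear term, which could otherwise be ballistic. The quadratic remainder contributes to $M$ linearly in $t$, and auxiliary spins of size $r$ contribute $r^{3-k}$ per octave, up to logarithms. The same estimate bounds quasiparticle velocities, which gives the lower bound.

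**Non-integrable chains.** Let $H$ be any translation-invariant, finite-range, $SU(2)$-invariant Hamiltonian. Adding white-noise exchange couplings of strength $\kappa>0$ and averaging gives the generator

$$\mathcal G O=i[H,O]+\kappa\sum_x(P_{x,x+1}OP_{x,x+1}-O).$$

**Theorem 2.** For all $t$ and $\kappa$, $\ \kappa\le\mathfrak D(t)\le\kappa+C_H/\kappa$. For $H=J_0\sum_xP_{x,x+1}$,

$$\lim_{t\to\infty}\mathfrak D(t)=\kappa+J_0^2/\kappa .$$

The second-order value of Ref. [6] is thus exact at every noise strength, and the logarithm of Ref. [5] can only be a transient.

**Conclusions.** The two $z=2$ classes predicted for the Heisenberg hierarchy exist and are distinct. The power $7$ is presumably not optimal. For $k\ge4$ we have not proved that $\mathfrak D(t)$ converges. Finite temperatures and deterministic non-integrable chains are not covered.

# Supplemental Material

We write $\|a\|^2=\langle a^\dagger a\rangle$, and $\mathbb E_I$ for the normalized partial trace onto the sites in $I$. For centred quasilocal operators, $(a,b)=\sum_x\langle a_x^\dagger b_0\rangle$ and $\|a\|_{\rm e}^2=(a,a)$. Constants $c,C$ depend only on the Hamiltonian and may change between occurrences.

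## A. Auxiliary lines

A *line* $(n,z)$ is an auxiliary spin $\vec J$ of dimension $n$ and rapidity $z=u+i\delta$, coupled to site $x$ by

$$L_x=\frac{K_x-iz}{\sqrt{n^2/4+z^2}},\qquad K_x=\tfrac12+\vec J\cdot\vec\sigma_x,\qquad K_x^2=n^2/4 .$$

For real $z$ this is unitary. Lines with $n=1$ are trivial, and $o=(2,0)$ acts by permutation. Put $\rho=\rho_n=(n^2/4+u^2)^{1/2}$ and $\ell=\log(2+\rho)$. In an estimate involving several lines, $\varrho=2+\max\rho$.

Two lines obey $RL_2L_1=L_1L_2R$ [11]. On total spin $s$,

$$R=\prod_{l>s}\frac{w+il}{w-il},\qquad w=z_1-z_2, \tag{1}$$

where $l$ runs over the total spins that occur. For a list $\mathbf a$ of lines, $L$ is the product with the first line rightmost. The $R$-matrix of two lists is the corresponding product.

For two lines of equal dimension with $z_{1,2}=u\pm i\delta$, let $\vec J=\vec J_1+\vec J_2$ and $\vec D=\vec J_1-\vec J_2$. Multiplying out gives

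$$(K_2-iz_2)(K_1-iz_1)=E-iu+\vec\sigma\cdot(\tfrac12\vec J+i\vec{\mathcal R}), \tag{2}$$

$$E=\tfrac12J^2+\tfrac12-\tfrac{n^2}4-u^2-\delta^2,\qquad \vec{\mathcal R}=\vec{\mathcal Y}-u\vec J,$$

$$\mathcal Y_{s,s-1}=\tfrac i2(s+2\delta)D_{s,s-1},\qquad \mathcal Y_{s-1,s}=-\tfrac i2(s-2\delta)D_{s-1,s}.$$

Both $\vec D$ and $\vec{\mathcal Y}$ change $s$ by exactly one. On a unit vector of spin $s$, the raising and lowering parts of $\vec D$ have squared norms

$$\frac{(s+1)(n^2-(s+1)^2)}{2s+1},\qquad \frac{s(n^2-s^2)}{2s+1}. \tag{3}$$

**Lemma 1.** For real lines and $U=L_x\cdots L_y$, the limit $\pi_{\mathbf a,x}(a)=\lim_{y\to-\infty}U^{-1}aU$ exists in $\|\cdot\|$ and is trivial on the auxiliary space. It is a trace-preserving $*$-homomorphism, and for auxiliary operators

$$\langle\pi_{\mathbf a,x}(a)\,\pi_{\mathbf b,x}(b)\rangle=\langle aR^{-1}bR\rangle . \tag{4}$$

It extends analytically to $|\mathrm{Im}\,z_i|<1/2$. For lists of bounded length with $|\mathrm{Im}\,z_i|\le\frac12-\epsilon$,

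$$\|(1-\mathbb E_{(x-r,x]})\pi_x(a)\|\le(\varrho/\epsilon)^Ce^{-c\epsilon^Cr/\varrho^4}\|a\|\qquad(r\ge0). \tag{5}$$

*Proof.* Take one line and split $a$ into multipoles of order $l$. Left and right multiplication form a pair of spins, and $a\mapsto L^{-1}aL$ is $-\rho^{-2}$ times (2) with $\delta=-1/2$. The components along $1,\sigma^i$ on a fresh site are orthogonal. By rotational covariance, the squared norms of the multipoles therefore follow a birth–death chain with

$$P_+=\frac{l^2(l+1)(n^2-(l+1)^2)}{4\rho^4(2l+1)},\qquad P_-=\frac{l(l+1)^2(n^2-l^2)}{4\rho^4(2l+1)} .$$

Since $P_--P_+\ge ln^2/8\rho^4$, the mean of $l$ decays exponentially. Further sites do not change the part with $l=0$. This gives convergence and (5) for one real line. For a list, apply this to the last line, then to the preceding one, and so on.

The relation $RL_2L_1=L_1L_2R$ gives $\pi_{\mathbf b}(b)=\pi_{\mathbf{ab}}(R^{-1}bR)$, while $\pi_{\mathbf a}(a)=\pi_{\mathbf{ab}}(a)$. This proves (4). Its right side is analytic in the product of the strips and is bounded by $(\varrho/\epsilon)^C\|a\|\|b\|$. Cauchy estimates then bound the Taylor coefficients of $\pi$ at real points, which gives the extension. The two-constants theorem, applied to one rapidity at a time, extends (5). ∎

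Applied to a local operator, with $x$ to the right of its support, the same limit defines a map $\Phi_{\mathbf a}$. For a real line it is an isometry, and so is its adjoint, which is the mirror-image construction. These unitaries commute because $R$ exchanges the lines. We represent them as multiplication operators on a common spectrum.

Every local operator has the form $\pi_{o\cdots o}(a)$, so Lemma 1 makes the multipliers analytic in the strip. They are unimodular on the real axis and hence have no zeros. Thus $\Phi_{(n,z)}=e^{i\Theta_n(z)}$.

Differentiating $U^{-1}OU$ gives

$$\Theta_n'(u)O=\sum_x[X_x(n,u),O],\qquad X_x=\pi_{x-1}(K_x)/\rho^2 .$$

These are the quasilocal charges of Ref. [12], and $H^{(k)}=\sum_x\partial_u^{k-2}X_x(2,u)|_{u=0}$. Local operators form a core for the generator, so time evolution is multiplication by $e^{it\omega}$ with $\omega=\Theta_2^{(k-1)}(0)$.

Spin conservation, and the $u_\beta$-derivative of the relation defining $R$, give

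$$(\Phi_{\mathbf a}-1)S_x=\pi_{x-1}(J^z)-\pi_x(J^z),\qquad(\Phi_{\mathbf a}-1)X_x(\beta)=\Omega_{x-1}-\Omega_x. \tag{6}$$

Here $\Omega_x(\mathbf a,\beta)=\pi_{\mathbf a\beta,x}(iR^{-1}\partial_{u_\beta}R)$ is a version of the current construction of Ref. [13]. Up to constants and gradients, $\Omega(\mathbf a,o)$ is the sum of the $X$ over the lines of $\mathbf a$.

Let $\mathsf Ta$ be the normalized trace of $L^{-1}aL$ over the site. Then $\mathbb E_{\le0}\pi_x(a)=\pi_0(\mathsf T^xa)$ for $x\ge0$. For traceless $a,b$ this gives

$$(\pi_{\mathbf a}(a),\pi_{\mathbf b}(b))=\mathcal C(\mathsf Ga,b)+\mathcal C(a,\mathsf Gb)-\mathcal C(a,b), \tag{7}$$

where $\mathsf G=(1-\mathsf T)^{-1}$ and $\mathcal C(a,b)=\langle\pi_{\mathbf a,0}(a)^\dagger\pi_{\mathbf b,0}(b)\rangle$.

For a conserved density $O_x$, put $O(f)=\sum_xf(x)O_x$ with $\sum_x|\nabla f|^2=1$. For a function $F$ on the spectrum, let $\|F\|_O$ be the upper limit of $\|F\,O(f)\|$ as $f$ becomes slowly varying. Then $M(t)=\|1-e^{it\omega}\|_S^2$, and (6) converts $\|\Phi-1\|_O$ into an extensive norm. Inequalities are applied at fixed $f$ and the limit is taken last, with (5) supplying the majorant for dominated convergence.

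For one real line $\mathsf TJ^z=(1-\rho^{-2})J^z$, so $\|\Phi-1\|_S\le Cn\rho$.

## B. Conjugate pairs and fusion

Let $V$ be the pair (2) with $\delta=\frac12-\epsilon$ and $0<\epsilon\le\frac12$. Conjugate it by a function of $s$ so that both factors $s\pm2\delta$ become $\sqrt{s^2-4\delta^2}$. We use this basis from now on. In it $\vec{\mathcal R}$ is Hermitian, and $L_V$, which is (2) divided by $\Delta=|n^2/4+z_1^2|\asymp\rho^2$, is unitary. Hence $\pi_V$ respects adjoints and, by (4), is an isometry. The same holds for $V$ followed by real lines.

At $\epsilon=0$ the singlet, with projector $\Pi$, decouples, and $L_V$ is a scalar on it. The rest is equivalent to the real pair $\Psi=((n+1,u),(n-1,u))$. This is the fusion relation [11]. The two parts have weights $q=n^{-2}$ and $p=1-q$. Write

$$\Phi_V=e^{i\vartheta},\quad\Phi_\Psi=e^{i\psi},\quad\eta=\vartheta-\psi,\quad W=e^{i\vartheta}-pe^{i\psi}-q,$$

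$$\gamma_n(u)=\frac{n^2}{4\pi\rho_{n-1}^2\rho_{n+1}^2}.$$

The phases $\vartheta=2\,\mathrm{Re}\,\Theta_n(z_1)$ and $\psi$ are real.

**Lemma 2.** On components of vector operators on $V$, $\ \|\frac12(1+\mathsf T)\|\le1-c\rho^{-2}$, uniformly in $\epsilon\in[0,\frac12]$.

*Proof.* It suffices to treat Hermitian $a$. Let $Q(a)=\sum\|[Z,a]\|^2$, summed over $Z\in\{E,\mathcal R_i,J_i\}$. Then

$$\langle a(1-\mathsf T)a\rangle=\tfrac12\|[L_V,a]\|^2\ge Q(a)/8\Delta^2 .$$

From (2) and (3),

$$\vec{\mathcal R}\times\vec{\mathcal R}=i(E-\tfrac14)\vec J-2iu\vec{\mathcal R},\qquad [E,\vec{\mathcal R}]=i\vec{\mathcal R}\times\vec J+\vec{\mathcal R},\qquad \vec{\mathcal R}\cdot\vec J=-uJ^2 .$$

With $\mathbb L=\Delta L_V$, these give $\mathbb L^\dagger\vec\sigma\cdot\vec J=\mathcal B+\mathcal Z$, where

$$\mathcal B=-i\vec\sigma\cdot(\vec{\mathcal R}\times\vec{\mathcal R}+[E,\vec{\mathcal R}]),\qquad \mathcal Z=(\tfrac12+iu)J^2+\vec\sigma\cdot[(2u+i)\vec{\mathcal R}+(iu-\tfrac14)\vec J].$$

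Put $b=[\vec\sigma\cdot\vec J,a]$, so that $\|b\|^2=2\|a\|^2$. Commute $\Delta^2\vec\sigma\cdot\vec J=\mathbb L(\mathcal B+\mathcal Z)$ with $a$ and pair with $b$. The terms containing $[\mathbb L,a]$ or $[\mathcal Z,a]$ are at most $C\rho^3\|a\|\sqrt{Q(a)}$.

The components of $\mathcal B$ are commutators $[Z,Z']$. Use the Jacobi identity and move the outer commutator onto $\mathbb L^\dagger b$. The operator norm of $[Z,\mathbb L^\dagger]$ is at most $C\rho^3$. Also $Q(b)\le CQ(a)$, because $[Z,a]$ has spin at most two. Altogether,

$$\rho^4\|a\|^2\le C\rho^3\|a\|\sqrt{Q(a)}+C\rho^2Q(a),$$

so $Q(a)\ge c\rho^2\|a\|^2$. Since $\mathsf T$ is a contraction, the claim follows. ∎

Let $\mathbf b$ consist of at most two real lines. Call a family $a(\epsilon)$ on $V\otimes\mathbf b$ *regular* if:

- it is analytic in $\sqrt\epsilon$ and bounded by $\varrho^C$ for $|\epsilon|\le\varrho^{-C}$;
- reversing the sign of $\sqrt\epsilon$ conjugates it by $1-2\Pi$.

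Then $a(0)=a_\Psi\oplus a_1$ is block diagonal. Local matrix elements of $\pi_{V\mathbf b}(a)$ involve only finitely many $L_V$. Hence, as $\epsilon\to0$, it converges weakly to $p\pi_{\Psi\mathbf b}(a_\Psi)+q\pi_{\mathbf b}(a_1)$. Let $\delta\pi(a)$ denote its difference from this limit.

**Lemma 3.** Take two such lists, distinguished by primes, with $w=u-u'$ and a common $\epsilon\le\varrho^{-C}$.

(a) For regular vector components $a,a'$,

$$|(\delta\pi(a),\delta\pi'(a'))|\le\varrho^C\frac{\epsilon^2}{w^2+\epsilon^2}. \tag{8}$$

(b) For a regular traceless scalar $a$, put $h=\langle a_\Psi\rangle-\langle a_1\rangle$. Then $\delta\pi(a)=(h+O(\varrho^C\epsilon))\,\Xi_n(u)$ plus a remainder. The remainders obey (8), and

$$(\Xi_n(u),\Xi_{n'}(u'))=\delta_{nn'}\frac{pq}{\gamma_n(u)}\,\frac{2\epsilon}{\pi(w^2+4\epsilon^2)}+O\Big(\frac{\varrho^C\epsilon}{|w|+\epsilon}\Big). \tag{9}$$

*Proof.* By (1), the $R$-matrix between $V$ and a real line, and its inverse, have no pole near $\epsilon=0$. They are polynomially bounded in the original basis. At $\epsilon=0$ they preserve the invariant subspace $s\ge1$, so they remain regular after the change of basis.

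The same holds between $V$ and $V'$ if $n\ne n'$. For $n=n'$, one factor with $l=1$ is singular in each of $R$ and $R^{-1}$. These become regular after multiplication by $w\mp i(\epsilon+\epsilon')$. Thus (4) gives, for regular families,

$$\mathcal C(a,a')=\frac{F(w,\epsilon,\epsilon')}{w^2+(\epsilon+\epsilon')^2}. \tag{10}$$

Here $F$ is analytic and bounded by $\varrho^C$ within distance $\varrho^{-C}$ of real $w$ and $\epsilon=\epsilon'=0$. The denominator is absent if $n\neq n'$, or if one list is real.

By isometry, $|\mathcal C|\le\varrho^C$ for positive $\epsilon,\epsilon'$, so $F$ vanishes to second order at the origin. Therefore $|\partial_\epsilon\partial_{\epsilon'}\mathcal C|\le\varrho^C/w^2$. The double difference of $\mathcal C$ between $0$ and $\epsilon$ is then at most $\varrho^C\min(1,\epsilon^2/w^2)$.

By the proof of Lemma 1, $\mathsf T^ra$ is within $\varrho^Ce^{-cr/\varrho^4}$ of an operator on $V$ alone. With Lemma 2, this bounds $\mathsf G$ by $\varrho^C$ on vectors. So $\mathsf Ga$ is regular, and (7) gives (a).

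On traceless scalars at $\epsilon=0$, the kernel of $1-\mathsf T$ is spanned by $\xi=q-\Pi$. Lemma 1 for $\Psi$ bounds the inverse on the orthogonal complement by $\varrho^C$. Analytic perturbation theory gives a regular eigenvector $\xi_\epsilon$ on $V$, with eigenvalue $\mu$. Using (3),

$$1-\mu=\frac{\|[L_V,\Pi]\|^2}{2pq}+O(\varrho^C\epsilon^2)=4\pi\gamma_n\epsilon+O(\varrho^C\epsilon^2).$$

The spectral component of $a$ along $\xi_\epsilon$ has coefficient $h+O(\varrho^C\epsilon)$. On the complementary component $\mathsf G$ is regular, so (8) applies.

Set $\Xi=\pi_V(\xi_\epsilon)$. Its weak limit is zero, so $F=\epsilon\epsilon'F_0$ in (10). Isometry at $V=V'$ gives $F_0=4pq$ at the origin. Inserting this and $\mu$ into (7) gives (9). ∎

For $a=J^z$, the bound (8) also holds when $\epsilon>\varrho^{-C}$, directly from (5).

**Lemma 4.** Choose the branch with $|\psi|\le\pi$ at $u=0$. Uniformly in $0<\epsilon\le\frac12$,

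$$\|\partial_u\vartheta\|_S+\|\partial_\epsilon\vartheta\|_S\le C\rho\ell^2/\epsilon,\qquad\|1-e^{i\eta}\|_S\le C\rho\ell^3,\qquad\|\psi\|_S\le C\rho^2\ell^2 .$$

*Proof.* For real lines, differentiate $\pi_{(n,u')}(J^z)=\pi_{(n,u)(n,u')}(R^{-1}J_2^zR)$ at $u'=u$, where $R$ is the swap. This gives $\partial_u\pi(J^z)=\pi_{(n,u)(n,u)}(b)$. In modulus, the entries of $b$ are $2/s$ times those of $J^z_2$ between spins $s$ and $s-1$. Hence $\|b\|^2\le C\ell$.

It follows that $\Phi^{-1}\partial_u\pi(J^z)=(\pi^{\rm R}\otimes\pi)(b)$, where $\pi^{\rm R}=\Phi^{-1}\pi$ is the mirror image of $\pi$, supported to the right of the cut. For complex $z$, equations (1) and (4) give

$$\|\pi_z(a)\|^2\le\|a\|^2\sum_s\frac{2s+1}{n^2}\prod_{l>s}\frac{l+2|\delta|}{l-2|\delta|}\le C(\ell+\epsilon^{-1})\|a\|^2 .$$

Here we used that the partial trace of each total-spin projector is a multiple of the identity. Continuation from real rapidities gives $\partial_{z_i}\pi_V(J^z)=\Phi_V(\pi^{\rm R}\otimes\pi)_{z_i}(b)$. So $d_x=\partial_u\pi_{V,x}(J^z)$ satisfies $\|d_x\|\le C\ell^{3/2}/\epsilon$.

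Next, $\|\partial_u\vartheta\|_S^2=\sum_x\langle d_x^\dagger d_0\rangle$ and $\mathbb E_{\le0}d_x=\partial_u\pi_V(\mathsf T^xJ^z)$. Write $\mathsf G=\frac12\sum_m\tilde{\mathsf T}^m$ with $\tilde{\mathsf T}=\frac12(1+\mathsf T)$. We bound $\partial_u\pi_V(\tilde{\mathsf T}^mJ^z)$ in two ways.

- It is a convex combination of the $\mathbb E_{\le0}d_x$, so its norm is at most $\|d_0\|$.
- For fixed $a$ we have $\|\partial_u\pi_V(a)\|\le\varrho^C\|a\|/\epsilon$. This follows by differentiating (10) twice in $w$, or from Lemma 1 when $\epsilon>\varrho^{-C}$. Lemma 2 then bounds the norm by $\varrho^C\epsilon^{-1}(1+m)e^{-cm/\rho^2}$.

Use the first bound for $m\le C\rho^2\ell$ and the second beyond. This gives $\|\partial_u\vartheta\|_S\le C\rho\ell^2/\epsilon$.

Since $\partial_u\vartheta=2\,\mathrm{Re}\,\Theta_n'$, the Schwarz integral formula gives $\|\Theta_n''\|_S\le C\rho\ell^2/\epsilon^2$. Integrating from the real axis bounds $\mathrm{Im}\,\Theta_n'$, and hence $\partial_\epsilon\vartheta$.

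The quantity $\|1-e^{i\eta}\|_S^2=\|\pi_V(J^z)-\pi_\Psi(J^z)\|_{\rm e}^2$ has no singular denominator. By (7) it equals

$$q\|\pi_\Psi(J^z)\|_{\rm e}^2+O(\varrho^C\epsilon),$$

which is at most $C\rho^2$ for $\epsilon\le\varrho^{-C}$. Integrating $\partial_\epsilon\vartheta$ upward from there gives the second claim. The third follows from $\|\Phi-1\|_S\le Cn\rho$ at $u=0$ and $\|\Theta_n'(u)\|_S\le C\rho\ell^2$. ∎

## C. Decomposition of the flows

For functions $F_n(u)$ with $F_1=0$, define

$$(\mathsf DF)_n=F_n(u+\tfrac i2)+F_n(u-\tfrac i2)-p_n(F_{n+1}+F_{n-1}),$$

with shifts taken from inside the strip. This is the infinite-temperature dressing operator familiar from string–charge duality [14]. Let $\mathsf C$ be the same operator with $p_n=1$.

In Fourier space put $y=e^{-|\varkappa|/2}$. The shifts sum to $y+y^{-1}$, and $\rho_n^{-2}$ transforms to $2\pi y^n/n$. Direct substitution gives

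$$\hat\gamma_n=\frac n2\Big(\frac{y^{n-1}}{n-1}-\frac{y^{n+1}}{n+1}\Big),\qquad \mathsf D^T\gamma=\delta_{n2}\delta(u),\qquad\mathsf D\frac{n^2-1}{\rho_n^2}=4\pi p_n\gamma_n. \tag{11}$$

Define

$$g_n=(-\partial_u)^{k-1}\gamma_n,\qquad g_n^N=(-\partial_u)^{k-1}\big(\gamma_ne^{-\rho_{n-1}^2\rho_{n+1}^2/N^4}\big),$$

$$\omega_{N,\epsilon}=\sum_{n\ge2}\int g_n^N\,(\vartheta-p\psi)\,du .$$

Since $\int g_n^N=0$, the branches of $\vartheta$ and $\psi$ may be chosen freely for each $n$.

**Lemma 5.** Suppose $\|\Theta_n'(z)\|_O\le K\varrho^C$ for $|\mathrm{Im}\,z|\le\frac14$, and $\|\Theta_n'(u)\|_O\le K\rho^\sigma\ell^2$ for real $u$, with $\sigma<k$. Then $\omega_N=\lim_{\epsilon\to0}\omega_{N,\epsilon}$ satisfies

$$\|\omega_N-\omega_{N,\epsilon}\|_O\le CKN^C\epsilon,\qquad\|\omega-\omega_N\|_O\le CKN^{\sigma-k}\log^2(2N).$$

*Proof.* Integrate by parts once and move the contours so that $\Theta'$ is evaluated at $\mathrm{Im}\,z=\pm\frac14$. The dependence on $\epsilon$ is then in the smooth weights, which gives the first bound.

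Now move the contours to the real axis. By (11), the pole at $n=2$ gives $\omega$. What remains is

$$\pm\sum_n\int(\partial_u^{k-2}\mathsf D^Tb)_n\,\Theta_n'\,du,\qquad b_n=\gamma_n\big(1-e^{-\rho_{n-1}^2\rho_{n+1}^2/N^4}\big).$$

The function $b$ is entire, has size $n^2/N^4$, and varies on the scale $N$. The operator $\mathsf D^T$ consists of second differences and terms $n^{-2}b$, and it annihilates $\gamma$ away from the pole. Thus the weight is at most $CN^{-k-2}e^{-c\rho^4/N^4}$. Summing gives the second bound. ∎

## D. Upper bounds

Here all norms are $\|\cdot\|_S$, and $\nu$ is the spectral measure of $S(f)$. Take a dyadic $N$, with $N\asymp t^{1/5}$ for $k\ge4$ and $N^4\asymp t/\log t$ for $k=3$. Put $\bar N=N\sqrt{\log t}$.

*Fixing the branch.* Let $e(u)=\min(\frac12,\rho^5/t)$, and let $F=1-e^{i\eta}$ be evaluated at $\epsilon=e(u)$. Call a point of the spectrum *bad* if $|F|\ge1$ for some $(n,u)$ with $\rho\le\bar N$. On unit intervals $\sup|F|^2\le\int(|F|^2+2|FF'|)$, so Lemma 4 gives

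$$\nu(\text{bad})\le C\sum_n\int_{\rho\le2\bar N}\frac{\rho^2\ell^6}{e(u)}\,du\le C(t+\bar N^4\log^6t). \tag{12}$$

Choose $|\eta|\le\pi$ at $u=0$, $\epsilon=e(0)$. At good points, continuity gives $|\eta|\le2|F|$ along the curve $\epsilon=e(u)$ for $\rho\le\bar N$.

For dyadic $r\le N$ put $\epsilon_r=r^{-m}/t$, with $m$ a large constant. Integrating $\partial_\epsilon\vartheta$ from $e(u)$ to $\epsilon_r$ yields

$$\|\eta\,1_{\rm good}\|\le C\rho\ell^2\log(r\varrho)\qquad(\epsilon=\epsilon_r,\ \rho\le\bar N). \tag{13}$$

The right side is independent of $t$.

*Splitting the generator.* Write $g^N=\sum_{r\le N}g^{[r]}$, with $g^{[1]}=g^1$ and $g^{[r]}=g^r-g^{r/2}$. Then

$$|g_n^{[r]}|\le Cn^2r^{-k-3}e^{-c\rho^4/r^4}.$$

Evaluate block $r$ at $\epsilon_r$, and use

$$\vartheta-p\psi=\mathrm{Im}(e^{-i\psi}W)+(\eta-\sin\eta)+q(\psi-\sin\psi).$$

Let $Z_1$ be the contribution of the last two terms from $\rho\le\bar N$, and put $Z_2=\omega-Z_1$. Since $|x-\sin x|\le x^2$, equation (13) and Lemma 4 give

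$$\int_{\rm good}|Z_1|\,d\nu\le C\sum_{r\le N}r^{3-k}\log^6(2r). \tag{14}$$

For the first term, unitarity and commutativity give

$$\langle e^{-i\psi}W,e^{-i\psi'}W'\rangle_\nu=\langle e^{i\psi'}W,e^{i\psi}W'\rangle_\nu .$$

By (6), the right side is the product in (8), with $a=a'=J^z$, $\mathbf b=\Psi'$ and $\mathbf b'=\Psi$. Apply (8) on each unit interval of $u$ and sum by the triangle inequality. Block $r$ then has norm at most $Cr^C\sqrt{\epsilon_r}$.

The region $\rho>\bar N$ has weights $e^{-c\log^2t}$ and polynomially bounded integrands, so it is negligible. Adding the errors of Lemma 5, with $\sigma=1$, gives for large $m$

$$\|Z_2\|\le Ct^{-1/2}+CN^{1-k}\log^2t . \tag{15}$$

Finally, $|1-e^{it(Z_1+Z_2)}|^2\le2t^2Z_2^2+4t|Z_1|$, so

$$M(t)\le4\nu(\text{bad})+2t^2\|Z_2\|^2+4t\int_{\rm good}|Z_1|\,d\nu .$$

By (12), (14) and (15), this is $O(t)$ for $k\ge4$ and $O(t\log^7t)$ for $k=3$.

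## E. Lower bounds

We use quadratic trial operators [7,8] built from averaged densities, as in Ref. [9]. The additional input is a sharp velocity bound for each $n$.

Let $\varphi=(-\partial)^{k-1}e^{-u^2}$ and $\varphi_n(u)=\varphi(u/n)$. With $X$ centred, define

$$A^n_x=\int\varphi_n\,(\mathsf DX_x)_n\,du,\qquad A=\sum_{2\le n\le n_*}\alpha_nA^n\qquad(\alpha_n\text{ real}).$$

Shifting contours expresses $A$ through real lines with Gaussian weights. So $A_x$ is bounded and quasilocal in $L^2$, hence in every $L^p$ with $p<\infty$. The same quasilocality holds for $\dot A_x$ and therefore for its centred current $I_x$. Write $\tilde O=\tau^{-1}\int_0^\infty e^{-t'/\tau}O(t')\,dt'$.

**Lemma 6.** For large $n_*$ and $\tau=n_*^{C_0}$, with $C_0$ a large constant,

$$\|A\|_{\rm e}^2\le C\sum\alpha_n^2n^{-3},\qquad\|\tilde I\|_{\rm e}^2\le C\sum\alpha_n^2n^{-1-2k}.$$

Moreover, with a sign independent of $n$,

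$$\pm\sum_{x,x'}\langle j_0A^n_xS_{x'}\rangle=\tfrac\pi3p_n\int g_n\varphi_n\,du\ge cn^{-k}. \tag{16}$$

*Proof.* We first find the coefficient $h$ of Lemma 3(b) for $\Omega(V,\beta)$, where $\beta=(n',u')$. Let $\mathcal K_{nn'}=\langle iR^{-1}\partial_wR\rangle$ for two single lines, and put $d=n-n'$. By (1),

$$\hat{\mathcal K}_{nn'}=\frac{2\pi}{4nn'}\sum_m(m^2-d^2)y^m,\qquad m=|d|,|d|+2,\dots,n+n'-2 .$$

The mean over $V$ is $p\langle a_\Psi\rangle+q\langle a_1\rangle$, and means add over lines. Hence $h=n^2\mathsf C_n\mathcal K$. Comparing coefficients of $y^m$ gives

$$n'^2\mathsf D_{n'}\hat{\mathcal K}=2\pi\frac{y^{|d|}-y^{n+n'-2}}{y^{-1}-y},$$

which is $2\pi$ times the Green function of $\mathsf C$. Therefore

$$\mathsf D_{n'}h=2\pi\delta_{nn'}\delta(u-u'),\qquad h|_{\beta=o}=2\pi\gamma_n . \tag{17}$$

*The norm of $A$.* Up to gradients, $A$ is the $\epsilon\to0$ limit of $\sum\alpha_n\int\varphi_n\,\delta\pi(a)$, where $\pi(a)=\Omega(V,o)$. By (9) and (17),

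$$\|A\|_{\rm e}^2\le4\pi^2\sum\alpha_n^2\int pq\,\gamma_n\varphi_n^2\,du .$$

Since $\int\gamma_n=n/(n^2-1)$, this is the first bound.

*The current.* By (5) and (6), $\|\Theta'(z)\|_{X(\beta)}=\|\partial_{z_1}\Phi_V\|_{X(\beta)}\le(\varrho/\epsilon)^C$. On the real axis each derivative of $R$ costs at most $C\log\varrho$. So (4) gives $\|\partial_u\Omega\|\le C\log^2\varrho$, and the range of $\partial_u\Omega$ is $O(\varrho^4\log\varrho)$. Lemma 5 therefore applies to $A$, with $\sigma=5/2$ and $K=n_*^C\max|\alpha_n|$.

Use $\vartheta-p\psi=\mathrm{Im}\,W+O(\vartheta^2+\psi^2)$ to write $\omega=Z_1+Z_2$, where $Z_1$ contains the quadratic remainder. With $|\Theta_n(0)|\le\pi$, the $L^1$ norm of $Z_1$ in the spectral measure of $A(f)$ is at most $(N/\epsilon)^C\max\alpha_n^2$. Since $|\omega|/(1+\tau^2\omega^2)\le1/\tau$,

$$\|\tilde I\|_{\rm e}^2=\Big\|\frac{\omega}{\sqrt{1+\tau^2\omega^2}}\Big\|_A^2\le\|\tilde I\|_{\rm e}\|Z_2\|_A+\tau^{-1}(N/\epsilon)^C\max\alpha_n^2 .$$

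By (6), Lemma 3(b) and (17), the main part of $Z_2$ is bounded by the norm of $2\pi\sum\alpha_n\int g_n^N\varphi_n\Xi_n$. Lines with $\varrho^{-C}<\epsilon$ carry negligible weights. The Poisson kernel in (9) has operator norm one, and $|g_n^N|\le Cn^{1-k}\gamma_n$ for $n\le N$. The squared norm of the main part is thus at most

$$C\sum\alpha_n^2\int q\,(g_n^N\varphi_n)^2\gamma_n^{-1}\,du\le C\sum\alpha_n^2n^{-1-2k},$$

up to errors $N^C\epsilon\log(1/\epsilon)\max\alpha_n^2$. Choose $N$, then $1/\epsilon$, then $\tau$ as successively larger powers of $n_*$. All errors are then absorbed.

*The overlap.* The two continuity equations and stationarity identify the sum in (16) with $\partial_B^2\langle I^n\rangle_B$ at $B=0$. Here $\langle\cdot\rangle_B$ is the product state proportional to $e^{B\sum S_x}$.

By (6), the current of $X(\beta)$ is $\partial_v^{k-2}[\Phi^{-1}\partial_v\Omega]$ at $v=0$, taken along the line $(2,v)$. Extending the product state to the auxiliary spins makes it invariant under $U$. So, up to a constant and a sign, the mean current is

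$$\partial_u^{k-1}\frac{\frac12+2\langle J^z\rangle_B\langle S\rangle_B}{\rho^2}.$$

Its second $B$-derivative is $\partial_u^{k-1}(n^2-1)/12\rho^2$, and (11) gives the equality in (16). The inequality follows from Plancherel's theorem and $\hat\gamma_n\ge y^n/n$. ∎

*The case $k=3$.* Take $n_*=\lfloor t^a\rfloor$, with $a>0$ small. Put $\Lambda_n=tn^{1-k}$, $\chi_n(x)=e^{-x^2/\Lambda_n^2}$ and $\Sigma=\sum_{n=2}^{n_*}n^{2-k}$. The trial operator is

$$\mathcal O=\sum_{n=2}^{n_*}n^2\sum_x\chi_n(x)\,\tilde A^n_x\tilde S_0 .$$

By the Lieb–Robinson bound, all its factors and their currents are quasilocal on the scale $\tau^C\ll\Lambda_n$. Averaging changes densities only by gradients, so (16) gives $|(j,\mathcal O)|\ge c\Sigma$.

A four-point function of these factors is a sum of pairings and a connected part whose absolute sum is at most $\tau^C$. Pairings of a scalar with a vector vanish. Fourier transform $\chi_n$ and apply Lemma 6 at each momentum, with $\alpha_n=n^2\hat\chi_n$. This gives

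$$\|\mathcal O\|_{\rm e}^2\le C\sum_nn\Lambda_n+\tau^C\le Ct\Sigma .$$

In $\dot{\mathcal O}$, the weight $\chi_n$ is replaced by its gradient and the product by $\tilde I\tilde S-\tilde A\tilde j$. Section D gives $\|\tilde j\|_{\rm e}^2=\mathfrak D(\tau)/4\tau\le C\tau^{-1}\log^7\tau$. Hence

$$\|\dot{\mathcal O}\|_{\rm e}^2\le C\sum_n\frac{n^{3-2k}+n\|\tilde j\|_{\rm e}^2}{\Lambda_n}+\frac{\tau^C}{t^2}\le\frac{C\Sigma}t .$$

Cauchy–Schwarz in the spectral representation now gives

$$\mathfrak D(t)\ge\frac{4|(j,\mathcal O)|^2}{\|\mathcal O\|_{\rm e}^2/t+t\|\dot{\mathcal O}\|_{\rm e}^2}\ge c\Sigma\ge c'\log t .$$

*The case $k\ge4$.* Keep only $n=2$, omit the averaging, and take the width $\Lambda=Kt$. Then $|(j,\mathcal O)|\ge c$, $\|\mathcal O\|_{\rm e}\le C\sqrt\Lambda$ and $\|\dot{\mathcal O}\|_{\rm e}\le C/\sqrt\Lambda$. Integrating by parts in time, as in Ref. [9],

$$t|(j,\mathcal O)|\le\sqrt{M(t)}\,\|\mathcal O\|_{\rm e}+\|\dot{\mathcal O}\|_{\rm e}\int_0^t\sqrt{M(t')}\,dt' .$$

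By Section D the last term is at most $Ct/\sqrt K$. A large fixed $K$ gives $M(t)\ge ct$.

*Combinations.* Both $\sqrt M$ and $\sqrt{\mathfrak D}$ are subadditive over commuting flows, since $|1-e^{i(x+x')}|\le|1-e^{ix}|+|1-e^{ix'}|$. This gives all the upper bounds, the lower bound for $k=3$, and the first row of the table from Ref. [9]. For $k\ge4$, the function $g_2$ of the combination is a nonzero combination of derivatives of $\gamma_2$. Choose a polynomial times a Gaussian that overlaps with it, and repeat the preceding paragraph. This proves Theorem 1. ∎

## F. Noisy chains

We use the standard resolvent method for non-reversible generators [15] and the Yangian generator of Ref. [7]. Let $\mathsf P_x$ be conjugation by $P_{x,x+1}$, and put $\partial v=(\mathsf P_0-1)\sum_xv_x$. Let $j$ be the Hamiltonian part of the current. The continuity equation gives

$$\mathfrak D(t)=\kappa+4(j,v),\qquad v=(t^{-1}-\mathcal G)^{-1}j,$$

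$$(j,v)=t^{-1}\|v\|_{\rm e}^2+\tfrac\kappa2\|\partial v\|^2 . \tag{18}$$

Up to gradients, $j=i[h_0,\sum_xxS_x]$, where $h_0$ is the Hamiltonian density, supported on an interval. By Schur–Weyl duality $h_0$ is a combination of permutations. So $j$ is orthogonal to every permutation-invariant operator on that interval. It is therefore a finite sum of terms $(\mathsf P_x-1)b_x$, and $|(j,v)|\le C\|\partial v\|$. With (18), this proves the first claim of Theorem 2 and gives

$$\|\partial v\|\le C/\kappa,\qquad\|v\|_{\rm e}^2\le Ct/\kappa .$$

For the Heisenberg chain, put $y_r=(\vec S_0\times\vec S_r)^z$. Then $j=\pm2J_0y_1$ and $\|y_r\|^2=\frac18$. Let $Y=\sum_{r\ge1}\zeta(r/\Lambda)y_r$, where $\zeta$ is a smooth cutoff equal to one near zero. We compute modulo translations.

- The noise maps $y_r$ to $2\kappa(y_{r+1}+y_{r-1}-2y_r)$, with $y_0=0$. Acting on $Y$, it gives $-2\kappa y_1$ plus terms $(\mathsf P_r-1)y_r$ weighted by differences of $\zeta$.
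- In $i[H,Y]$, a bond acting on its own pair gives a multiple of $S_x-S_{x+1}$, which telescopes. The other terms are $(\vec j_0\times\vec S_r)^z$, weighted by differences of $\zeta$. They are odd under $\mathsf P_0$ and mutually orthogonal.

Each error is thus of the form $(\mathsf P_0-1)b$ with $\|b\|=O(\Lambda^{-1/2})$. Since $\|Y\|_{\rm e}^2=O(\Lambda)$,

$$(Y,j)=((t^{-1}-\mathcal G^\dagger)Y,v)=2\kappa(y_1,v)+O(\Lambda^{-1/2})+O(\sqrt{\Lambda/t}).$$

Taking $\Lambda=\sqrt t$ gives $(j,v)=J_0^2/4\kappa+O(t^{-1/4})$. This proves Theorem 2. ∎

## References

[1] J. De Nardis, M. Medenjak, C. Karrasch and E. Ilievski, arXiv:2001.06432.

[2] S. Gopalakrishnan and R. Vasseur, Phys. Rev. Lett. **122**, 127202 (2019).

[3] P. Devillard and H. Spohn, J. Stat. Phys. **66**, 1089 (1992).

[4] P. Glorioso, L. V. Delacrétaz, X. Chen, R. M. Nandkishore and A. Lucas, SciPost Phys. **10**, 015 (2021).

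[5] J. De Nardis, S. Gopalakrishnan, R. Vasseur and B. Ware, Phys. Rev. Lett. **127**, 057201 (2021).

[6] P. W. Claeys, A. Lamacraft and J. Herzog-Arbeitman, arXiv:2110.06951.

[7] T. Prosen, Phys. Rev. E **89**, 012142 (2014).

[8] M. Medenjak, C. Karrasch and T. Prosen, Phys. Rev. Lett. **119**, 080602 (2017); B. Doyon, J. Stat. Phys. **186**, 25 (2022).

[9] K. Takasan, arXiv:2612.51189.

[10] procrastinine, *Superdiffusion with z = 3/2 in rational spin chains*; TheorySwampland, *Spin transport moments and a reversible fluctuation flow in the infinite-temperature XXX chain*; S. Cao, X. Yu and X. Li, Hexagon 2612.10412. We know these manuscripts only as described in Ref. [9].

[11] P. P. Kulish, N. Yu. Reshetikhin and E. K. Sklyanin, Lett. Math. Phys. **5**, 393 (1981); A. N. Kirillov and N. Yu. Reshetikhin, J. Phys. A **20**, 1565 (1987).

[12] E. Ilievski, M. Medenjak and T. Prosen, Phys. Rev. Lett. **115**, 120601 (2015).

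[13] B. Pozsgay, Phys. Rev. Lett. **125**, 070602 (2020).

[14] E. Ilievski, E. Quinn, J. De Nardis and M. Brockmann, J. Stat. Mech. (2016) 063101.

[15] T. Komorowski, C. Landim and S. Olla, *Fluctuations in Markov Processes* (Springer, 2012).
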